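\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\be}{\boldsymbol e}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{Inverse obstacle scattering with monostatic data over a finite time interval: obstacles of arbitrary shape from the echoes along one curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An antenna emits a pulse and records the echo at the same point until a finite time $T$. We prove that the echoes along one generic smooth curve, however short, determine every Lipschitz obstacle up to geodesic distance $T/2$. This range is optimal, and it includes parts which no reflected ray reaches. The boundary condition may be sound-soft, sound-hard, dissipative or mixed, and it is determined as well. The same conclusion on the shape holds for a perfect conductor probed by one dipole of fixed direction. We also prove that finite records of the echoes determine every bounded compactly supported potential. The curve may be replaced by a small ball, or by a sphere with an arbitrary smooth dent. The exact sphere is not covered. The proofs rest on a sharp continuation principle for the echo as a function of the position of the antenna.

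\medskip
\noindent AMS: 35R30, 35L05, 35B60, 78A46
\end{abstract}

\section{Introduction}

We ask how much of a scatterer is determined by its echoes. An antenna at $x$ emits a pulse and listens at $x$ until time $T$. The experiment is repeated as $x$ runs through a set $\Gamma$, the {\it aperture}. These are the {\it monostatic}, or {\it backscattering}, data of synthetic aperture sonar and radar. We work with the full wave equation, so multiple scattering is included.

Here is the precise setting. An {\it obstacle} $\cO=(D,\Sigma,\gamma,\beta)$ consists of
\begin{itemize}
\item a bounded open set $D\subset\R^3$ with Lipschitz boundary;
\item a set $\Sigma\subset\partial D$ which is the closure of its relative interior;
\item nonnegative functions $\gamma,\beta\in L^\infty(\partial D)$.
\end{itemize}
The sets $D$ and $\Sigma$ may be empty. Neither $D$ nor $\Omega=\R^3\setminus\overline D$ has to be connected. Let $\nu$ be the unit outward normal to $D$. For $y\in\Omega$ let $G(x,y,t)$ solve
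\begin{equation}\label{wave}
\begin{gathered}
(\partial_t^2-\Delta_x)G=\delta(x-y)\delta(t)\ \text{ in }\Omega\times\R,\qquad G=0\ \text{ for }t<0,\\
G=0\ \text{ on }\Sigma,\qquad \partial_\nu G=\gamma\,\partial_tG+\beta G\ \text{ on }\partial D\setminus\Sigma .
\end{gathered}
\end{equation}
Let $G_0$ be the solution without an obstacle. The {\it echo} at $x$ is the distribution
$$E(x,t)=(G-G_0)(x,x,t)$$
in the variable $t$. It is constructed in Section 2. An antenna which is a small ball gives equivalent data, see Remark \ref{ball}.

\medskip
\noindent{\bf Inverse Problem.} Let $\Gamma$ and $T<\infty$ be given. Which part of $\cO$ is determined by $E(x,t)$ for $x\in\Gamma$ and $t<T$?
\medskip

Our starting point is the enclosure method of Ikehata \cite{I1}. From the Laplace transform of one finite bistatic record, he extracts the first reflection points of a sound-soft obstacle and information on the curvature there. See \cite{I2,I3} for the monostatic version. He asks what happens for sound-hard and dissipative obstacles, for the Maxwell system, for an obstacle hidden behind another one, and for a receiver in the shadow. The leading asymptotics of the transform see only the nearest points of the obstacle, so the main difficulty is to get past those points.

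If the source is fixed and the wave is observed on a whole surface, one can use unique continuation for the wave equation. Isakov \cite{Is} obtained uniqueness for sound-hard obstacles in sharp time from such data. The echo, however, does not solve a wave equation in $(x,t)$. The uniqueness theorems for backscattering by obstacles in \cite{M,KR,C,LLS,LL} require convexity or closeness to a disk. In particular, Li and Liu \cite{LL} recently determined a convex obstacle and its impedance from the echoes on a surrounding sphere. For one-dimensional apertures, the theory in \cite{AQ,SU} concerns the linearized problem.

The result closest to ours is due to X.~Liu \cite{Liu}. He determines a planar sound-soft cavity from the time-harmonic echo on an open set, by continuing it analytically until it blows up at the boundary. We follow the same two-step plan. But a time-harmonic datum involves all times, and a finite record is not analytic in $x$. We therefore need a different continuation principle.

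We obtain uniqueness in all four situations asked about in \cite{I1}. In contrast to \cite{I1}, we use one pulse for each position of the antenna, and we prove uniqueness theorems rather than extraction formulae.

\subsection{The apertures}

Some condition on $\Gamma$ is necessary. If $\Gamma$ lies in a plane, then an obstacle and its mirror image have the same echoes on $\Gamma$.

A smooth function is {\it flat} at a point if it vanishes there with all its derivatives. It belongs to the Gevrey class $G^s$ if locally $|\partial^\alpha g|\le C^{|\alpha|+1}\alpha!^s$.

\begin{definition}
A set $\Gamma\subset\R^n$ is {\it ample} at $x_0\in\R^n$ if one of the following holds.

(A) For some $s>1$, every $G^s$ function which is defined near $x_0$ and vanishes on $\Gamma$ is flat at $x_0$.

(B) In some real analytic coordinates $(y',y_n)$ centered at $x_0$, the set $\Gamma$ contains the graph $y_n=g(y')$ of a smooth function $g$ which is flat at $0$ and does not vanish identically in any neighbourhood of $0$.
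\end{definition}

A ball is ample at each of its points. Much thinner sets are ample too.

\begin{proposition}\label{apertures}
{\rm(i)} The curve $\{x_0+(r,r^{\sqrt2},r^{\sqrt3}):0<r<1\}$ is ample at $x_0$. So is any sequence of its points which tends to $x_0$.

{\rm(ii)} Let $\Gamma\subset\R^3$ be a connected smooth surface which shares a nonempty open piece with a sphere or a plane $S$ and is not contained in $S$. Then $\Gamma$ is ample at some point of $\Gamma\cap S$.

{\rm(iii)} Let $\mathcal M$ be a compact manifold of positive dimension, for instance an interval or a closed surface. For a residual set of $\psi\in C^\infty(\mathcal M;\R^n)$, the set $\psi(\mathcal M)$ is ample at each of its points.
\end{proposition}

The proof is in the Appendix.

\subsection{Determining the obstacle and its boundary condition}

For an open set $U$, let $d_U(x,y)$ be the infimum of the lengths of the paths from $x$ to $y$ in $U$. Objects which belong to an obstacle $\cO_j$ carry the index $j$.

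\begin{theorem}\label{main}
Let $\cO_1$ and $\cO_2$ be obstacles, and let $\Gamma\subset\Omega_1\cap\Omega_2$ be ample at $x_0\in\Omega_1\cap\Omega_2$. Assume that
$$E_1(x,t)=E_2(x,t)\qquad\text{for }x\in\Gamma,\ t<T.$$
Then the following hold.

{\rm(i)} $\{x\in\Omega_1:d_{\Omega_1}(x_0,x)<T/2\}=\{x\in\Omega_2:d_{\Omega_2}(x_0,x)<T/2\}$.

{\rm(ii)} Let $z\in\partial D_1$ be the endpoint of a path of length less than $T/2$ which starts at $x_0$ and lies in $\Omega_1$ except for $z$. Then $D_1=D_2$ and $\Sigma_1=\Sigma_2$ near $z$. If $z\notin\Sigma_1$ and the coefficients $\gamma_j,\beta_j$ are continuous near $z$, then $\gamma_1=\gamma_2$ and $\beta_1=\beta_2$ near $z$.
\end{theorem}

We make three comments.
\begin{itemize}
\item The range is optimal. By finite propagation speed, the data do not depend on anything at geodesic distance more than $T/2$ from $\Gamma$. If $\Gamma$ is ample at each of its points, everything at a smaller distance is determined.
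\item There is no convexity, visibility or non-trapping assumption. The theorem covers back sides, cavities, and components hidden behind other components. If $T$ exceeds twice the geodesic distance from $x_0$ to every boundary point of both obstacles, then $D_1=D_2$.
\item For a curve, the data depend on two variables, as does the unknown surface. As far as we know, the theorem is new even when $\Gamma$ is a ball and the obstacles are smooth and sound-soft.
\end{itemize}

Next let $D$ be a perfect conductor, and fix a unit vector $\be$. The electric field of a dipole at $y$ with direction $\be$ is the causal solution of
$$(\partial_t^2+\curl\curl)G=\delta(x-y)\delta(t)\be\ \text{ in }\Omega\times\R,\qquad \nu\times G=0\ \text{ on }\partial D.$$
Its echo is the scalar $E(x,t)=\be\cdot(G-G_0)(x,x,t)$.

\begin{theorem}\label{maxwell}
Let $D_1$ and $D_2$ be perfect conductors with Lipschitz boundary whose echoes satisfy the assumptions of Theorem \ref{main}. Then {\rm(i)} holds, and $D_1=D_2$ near every point $z$ as in {\rm(ii)}.
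\end{theorem}

The method also applies to a moving bistatic pair. The segment between the transmitter and the receiver may cross the obstacle, so the receiver may lie in the shadow.

\begin{corollary}\label{bistatic}
Put $U=\Omega_1\cap\Omega_2$. Let $\Gamma\subset U\times U\subset\R^6$ be ample at $(p,p')\in U\times U$, and let $T>d_U(p,p')$. Assume that the solutions of \eqref{wave} satisfy $G_1(x,y,t)=G_2(x,y,t)$ for $(x,y)\in\Gamma$ and $t<T$. Then the conclusions of Theorem \ref{main} hold with $x_0=p$ and with $T-d_U(p,p')$ in place of $T$.
\end{corollary}

\subsection{Determining a potential}

For a potential $q$, define $G$ and $E$ in the same way from the operator $\partial_t^2-\Delta+q$ in $\R^3$. Rakesh and Uhlmann \cite{RU} ask whether the echoes on the unit sphere for $t\le2$ determine a smooth potential supported in the unit ball. They prove this when the angular derivatives of the difference of two potentials are controlled by the difference itself. They describe the general case as a long-standing open question.

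\begin{theorem}\label{potential}
There is an absolute constant $C_0$ with the following property. Let $q_1,q_2\in L^\infty(\R^3;\C)$ vanish for $|x|>r_0$. Let $\Gamma\subset\{|x|>r_0\}$ be ample at a point $x_0$ with $|x_0|>r_0$. If $T\ge C_0|x_0|$ and $E_1(x,t)=E_2(x,t)$ for $x\in\Gamma$ and $t<T$, then $q_1=q_2$.
\end{theorem}

By Proposition \ref{apertures}(ii), the question of \cite{RU} thus has a positive answer for all bounded potentials once the sphere is given any smooth dent and the time $2$ is replaced by $C_0$. For the refractive index, uniqueness from sources and receivers in an open set goes back to Lavrent'ev \cite{La}. His low frequency argument uses the data for all times.

The paper is organized as follows. Section 2 introduces the indicator function. Section 3 proves the continuation principle. Section 4 studies the indicator function near the boundary of an obstacle. The theorems are proved in Section 5, and Section 6 lists what remains open.

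\section{The indicator function and its delay}

Fix $\tau_0\ge1$ and put $\Pi=\{\tau\in\C:\re\tau\ge\tau_0\}$. We write
$$\langle u,v\rangle=\int uv\,dx,\qquad \Phi(x)=\frac{e^{-\tau|x|}}{4\pi|x|}.$$
The pairing is bilinear. A polynomially bounded holomorphic function $h$ on $\Pi$ is the Laplace transform of a distribution $\check h$ supported in $t\ge0$. We say that $h$ has {\it delay} $T$ if $\check h=0$ for $t<T$. This holds trivially when $T\le0$.

\begin{lemma}\label{PW}
Let $h$ be holomorphic on $\Pi$ and satisfy $|h|\le|P|$ there, where $P$ is a polynomial without zeros in $\Pi$. The following are equivalent.

{\rm(i)} $h$ has delay $T$.

{\rm(ii)} For every $T'<T$, $h(\tau)=O(e^{-T'\tau})$ as $\tau\to+\infty$ along the real axis.

{\rm(iii)} $|h(\tau)|\le|P(\tau)|\,e^{-T(\re\tau-\tau_0)}$ on $\Pi$.
\end{lemma}

\begin{proof}
This is a form of the Paley--Wiener theorem. We may assume $T>0$. Put $N=\deg P+2$. Then $\tau^{-N}h$ is the transform of a continuous function of size $O(e^{\tau_0t})$. Under (i) this function vanishes for $t<T$, which gives (ii).

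Under (ii), the function $e^{T'(\tau-\tau_0)}h/P$ is of exponential type. It is bounded on the real half-axis, and bounded by $1$ on $\partial\Pi$. By the Phragm\'en--Lindel\"of principle it is bounded in both quadrants of $\Pi$, and then bounded by $1$ in $\Pi$. Letting $T'\to T$ gives (iii).

Finally, (iii) implies (i) by shifting the contour in the inversion formula.
\end{proof}

We now construct the echoes. For an acoustic obstacle, let $\cV=\{v\in H^1(\Omega):v=0\text{ on }\Sigma\}$ and
$$\fa(u,v)=\int_\Omega(\nabla u\cdot\nabla v+\tau^2uv)\,dx+\int_{\partial D}(\gamma\tau+\beta)uv\,dS .$$
For a perfect conductor, let $\cV=H_0(\curl,\Omega)$ and
$$\fa(u,v)=\int_\Omega(\curl u\cdot\curl v+\tau^2u\cdot v)\,dx.$$
Define $R(\tau)f\in\cV$ by $\fa(R(\tau)f,v)=\langle f,v\rangle$ for all $v\in\cV$. Taking the real part of $\bar\tau\,\fa(u,\bar u)$ shows that this problem is coercive and that $\|R(\tau)\|_{L^2\to L^2}\le(|\tau|\re\tau)^{-1}$.

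For a potential, put $R(\tau)=(\tau^2-\Delta+q)^{-1}$ and $\Omega=\{|x|>r_0\}$, and choose $\tau_0^2\ge2\|q\|_\infty$. The same bound then holds with a factor $2$.

In all three cases $R(\tau)$ is holomorphic on $\Pi$ and symmetric for the bilinear pairing. It is the Laplace transform of the solution operator of the corresponding wave equation. Let $R_0(\tau)$ be the operator without a scatterer. Let $H(x,y,\tau)$ be the Schwartz kernel of $R(\tau)-R_0(\tau)$ on $\Omega\times\Omega$. In the Maxwell case $H$ denotes the $(\be,\be)$ entry of this kernel.

In the sense of distributions,
\begin{equation}\label{helm}
\Delta_xH=\tau^2H=\Delta_yH\quad\text{in }\Omega\times\Omega .
\end{equation}
In the Maxwell case this holds because solutions of $\curl\curl u+\tau^2u=0$ are divergence free. By ellipticity, $H$ is smooth. We define the {\it indicator function} by
$$I(x,\tau)=H(x,x,\tau).$$

Let $f_{x,\rho}$ be the characteristic function of the ball $B(x,\rho)$ divided by its volume. In the Maxwell case we multiply it by $\be$. The mean value theorem for \eqref{helm} gives, for balls whose closures lie in $\Omega$,
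\begin{equation}\label{mean}
\langle f_{x,\rho},(R-R_0)f_{y,\rho}\rangle=\mu(\tau\rho)^2H(x,y,\tau),\qquad \mu(\zeta)=\frac{3(\zeta\cosh\zeta-\sinh\zeta)}{\zeta^3}.
\end{equation}
Here $\mu(0)=1$, and $|\mu(\zeta)|\ge1/2$ for $|\zeta|\le1$. Hence $H$ is holomorphic in $\tau$. If $x$ and $y$ have distance at least $d$ from $\partial\Omega$, where $0<d\le1$, the choice $\rho=d/(2|\tau|)$ gives
\begin{equation}\label{bound}
|H(x,y,\tau)|\le Cd^{-3}|\tau|^3\qquad(\tau\in\Pi)
\end{equation}
with an absolute constant $C$.

So $H$ has an inverse Laplace transform, which is $G-G_0$, and the echo is $E(x,\cdot)=\check I(x,\cdot)$. Two echoes at $x$ agree for $t<T$ exactly when $I_1(x,\cdot)-I_2(x,\cdot)$ has delay $T$.

\begin{remark}\label{ball}
In \cite{I1,I2} the initial velocity is the characteristic function of a ball $B=B(x,\eta)$ with $\overline B\subset\Omega$. By \eqref{mean}, the integral over $B$ of the scattered wave has Laplace transform $|B|^2\mu(\tau\eta)^2I(x,\tau)$. We have $\mu(\tau\eta)\sim3e^{\tau\eta}/(2\tau^2\eta^2)$ as $\tau\to+\infty$. By Lemma \ref{PW}(ii), this integral agrees for two obstacles for $t<T-2\eta$ if and only if their echoes at $x$ agree for $t<T$.
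\end{remark}

\section{Continuation of the indicator function}

\begin{definition}
Let $U\subset\R^n$ be open and let $L>0$. A function $F$ on $U\times\Pi$ has {\it slowness} $L$ if $F(x,\tau)=V(\iota x,\tau)$, where $\iota:\R^n\to\R^N$ is a linear isometry and $V$ has the following properties. It solves $\Delta V=L^2\tau^2V$ in an open set containing $\iota U$, it is holomorphic in $\tau$, and on each compact set it is bounded by $M|\tau|^m$ for some $M$ and $m$.
\end{definition}

For two scatterers we put
\begin{equation}\label{F}
U=\Omega_1\cap\Omega_2,\qquad K=H_1-H_2,\qquad F(x,\tau)=K(x,x,\tau).
\end{equation}
By \eqref{helm} and \eqref{bound}, $K$ has slowness $\sqrt2$ on $U\times U$. The function $F$ has slowness $2$ on $U$: take $V(X,\tau)=K(\sqrt2X,\tau)$ and $\iota x=(x,x)/\sqrt2$. In the rest of this section, $F$ is any function of slowness $L$.

\subsection{Continuation from one point}

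\begin{lemma}\label{growth}
For every compact $\mathcal K\subset U$ there is $r>0$ with the following property. Let $\alpha$ be a multi-index and let $0<\delta\le1$. For $x\in\mathcal K$, the function $z\mapsto\partial^\alpha F(x+z,\tau)$ extends holomorphically to $\{z\in\C^n:|z|\le r\}$, and
\begin{align}
|\partial^\alpha F(x+z,\tau)|&\le M|\tau|^me^{4L|\tau||z|},\label{g1}\\
|\partial^\alpha F(x+\zeta\omega,\tau)|&\le M|\tau|^me^{(1+\delta)L|\tau||\zeta|}\label{g2}
\end{align}
for real unit vectors $\omega$ and $\zeta\in\C$ with $|\zeta|\le r$. The constants $M$ and $m$ depend on $\alpha$ and $\delta$.
\end{lemma}

\begin{proof}
Choose $r$ so that the closed $5r$-neighbourhood of $\iota\mathcal K$ lies in the domain of $V$. The function $V(X,\tau)e^{iL\tau\sigma}$ is harmonic in $(X,\sigma)\in\R^{N+1}$. On the sphere of radius $\rho\le5r$ about $(\iota x,0)$ it is bounded by $M|\tau|^me^{L|\tau|\rho}$. Inside that sphere it is given by the Poisson integral, whose kernel is a constant times
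$$\frac{\rho^2-Z\cdot Z}{\rho\,(\rho^2-2Z\cdot Y+Z\cdot Z)^{(N+1)/2}},\qquad|Y|=\rho.$$

For complex $Z$ with $|Z|\le\rho/4$ we have $|-2Z\cdot Y+Z\cdot Z|\le\frac9{16}\rho^2$. This gives the holomorphic extension, and the choice $\rho=4|z|$ gives \eqref{g1}.

Now let $Z$ be $\zeta$ times a real unit vector. The quadratic in the denominator equals $(\rho-\zeta e^{i\vartheta})(\rho-\zeta e^{-i\vartheta})$ for a real $\vartheta$, so its modulus is at least $(\rho-|\zeta|)^2$. The choice $\rho=(1+\delta)|\zeta|$ gives \eqref{g2}.

This proves the case $\alpha=0$. Apply this case to $V$ itself, and use Cauchy's estimate on a radius comparable to $1/|\tau|$. It follows that the derivatives of $V$ are polynomially bounded in $\tau$ on compact sets. They solve the same equation as $V$, so the argument applies to them.
\end{proof}

The bounds just proved grow exponentially along $\partial\Pi$, so Lemma \ref{PW} cannot be applied at complex points. Instead we apply it to each Taylor coefficient separately. The resulting lemma is a causal, quantitative relative of Boman's local vanishing theorem \cite{B}. Compare Lebeau's strong unique continuation theorem for the wave equation \cite{Le}.

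\begin{lemma}\label{taylor}
Let $g(\zeta,\tau)=\sum_kg_k(\tau)\zeta^k$ be holomorphic for $|\zeta|\le r$ and $\tau\in\Pi$, with
$$|g(\zeta,\tau)|\le M|\tau|^me^{\Lambda|\tau||\zeta|}.$$
Assume that every $g_k$ has delay $T$. Let $\delta>0$ and $r_\delta=\frac{r\log(1+\delta)}{2(1+\delta)}$. Then for $|\zeta|\le r_\delta$,
$$g(\zeta,\tau)=O\big(\tau^me^{-(T-(1+\delta)\Lambda|\zeta|)\tau}\big)\qquad(\tau\to+\infty).$$
\end{lemma}

\begin{proof}
For $k\ge1$ use Cauchy's estimate on the circle of radius $\min(r,k/(\Lambda|\tau|))$. Since $\re\tau>0$, we get
$$|g_k(\tau)|\le M|\tau|^m\Big(\frac ek\Big)^k\max\Big(\Lambda|\tau|,\frac kr\Big)^k\le\Big|M\tau^m\Big(\frac ek\Big)^k\Big(\Lambda\tau+\frac kr\Big)^k\Big| .$$
The polynomial on the right has no zeros in $\Pi$. So Lemma \ref{PW}(iii) improves this bound by the factor $e^{-T(\tau-\tau_0)}$ for real $\tau$.

We may assume $\zeta\ne0$. Use the inequality $(e\xi/k)^k\le w^{-k}e^{w\xi}$, valid for $\xi,w>0$, with $\xi=\Lambda\tau+k/r$ and $w=(1+\delta)|\zeta|$. It gives
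$$|g_k(\tau)\zeta^k|\le M\tau^me^{-T(\tau-\tau_0)}e^{\Lambda w\tau}\Big(\frac{e^{w/r}}{1+\delta}\Big)^k .$$
This also holds for $k=0$. Since $e^{w/r}\le(1+\delta)^{1/2}$, we can sum over $k$.
\end{proof}

\begin{proposition}\label{propagation}
Assume that $\partial^\alpha F(x_0,\cdot)$ has delay $T$ for all $\alpha$. Then $\partial^\alpha F(x,\cdot)$ has delay $T-L\,d_U(x_0,x)$ for all $x\in U$ and all $\alpha$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be a path from $x_0$ to $x$ in $U$, of length $\ell$. Take $r$ from Lemma \ref{growth} and fix $0<\delta\le1$. Suppose that all derivatives of $F$ have delay $T'$ at a point $x'\in\mathcal K$. Apply Lemma \ref{taylor} to $\partial^\alpha F(x'+\zeta\omega,\tau)$, using \eqref{g2}, and then apply Lemma \ref{PW}(ii). We find that all derivatives of $F$ have delay
$$T'-(1+\delta)^2L|x''-x'|$$
at every real point $x''$ with $|x''-x'|\le r_\delta$.

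The radius $r_\delta$ does not depend on $\alpha$ or $x'$. Finitely many such steps along $\mathcal K$ give the delay $T-(1+\delta)^2L\ell$ at $x$. Now let $\delta\to0$ and take the infimum over the paths.
\end{proof}

\subsection{Continuation from an ample set}

\begin{proposition}\label{thin}
Let $\Gamma\subset U$ be ample at $x_0\in U$. If $F(x,\cdot)$ has delay $T$ for all $x\in\Gamma$, then $\partial^\alpha F(x_0,\cdot)$ has delay $T$ for all $\alpha$.
\end{proposition}

\begin{proof}
For $\varphi\in C_c^\infty((-\infty,T))$ put
$$F_\varphi(x)=\int\check F(x,t)\varphi(t)\,dt=\frac1{2\pi i}\int_{\re\tau=\tau_0}F(x,\tau)\tilde\varphi(\tau)\,d\tau,\qquad\tilde\varphi(\tau)=\int e^{\tau t}\varphi(t)\,dt.$$
The function $F_\varphi$ is smooth and vanishes on $\Gamma$. We must show that it is flat at $x_0$.

{\it Case} (A). Let $k=|\alpha|\ge1$. By \eqref{g1} for $F$, and Cauchy's estimate on a polydisc of radius $\min(r,k/|\tau|)/\sqrt n$,
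$$|\partial^\alpha F(x,\tau)|\le M|\tau|^mC^k(k+|\tau|)^k$$
for $x$ near $x_0$. Here $M$, $m$ and $C$ are independent of $\alpha$. If $\varphi\in G^s$, then $|\tilde\varphi(\tau)|\le Ce^{-c|\tau|^{1/s}}$ on $\partial\Pi$. Integrating gives $|\partial^\alpha F_\varphi|\le C^{k+1}k!^s$. Thus $F_\varphi\in G^s$ near $x_0$, and by (A) it is flat at $x_0$. Since $s>1$, such $\varphi$ are dense among the test functions. This proves the claim.

{\it Case} (B). Write $F$ in the coordinates $(y',y_n)$, and put $F_k(y',\tau)=\partial_{y_n}^kF(y',0,\tau)$. The coordinates are analytic. Hence \eqref{g1} shows that $F_k$ is holomorphic near $y'=0$ and bounded there by $M|\tau|^me^{C|\tau||y'|}$. We prove the following two statements by induction on $k$.
\begin{enumerate}
\item[(a)] All $y'$-derivatives of $F_k$ at $0$ have delay $T$.
\item[(b)] For each $T'<T$, the function $F_k(y',\cdot)$ has delay $T'$ for all real $y'$ near $0$.
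\end{enumerate}
Statement (a) implies (b), by Lemma \ref{taylor} on the lines through $0$ and Lemma \ref{PW}(ii).

Assume (b) for all indices less than $k$, and fix $\varphi$. Then $F_\varphi=y_n^k\Psi$ near $0$ with $\Psi$ smooth. The function $\Psi(y',g(y'))$ vanishes on the open set $\{g\ne0\}$, whose closure contains $0$. So it is flat at $0$. Since $g$ is flat at $0$, the function
$$\Psi(y',0)=\frac1{k!}\,\partial_{y_n}^kF_\varphi(y',0)$$
is flat at $0$ as well. This is (a) for the index $k$. Statement (a) for all $k$ is the assertion of the proposition.
\end{proof}

\section{Asymptotic behaviour of the indicator function near the boundary}

In this section $\tau$ is real and large, and $d=\tau^{-2}$. A quantity is {\it negligible} if it is $O(e^{-c\tau})$ for some $c>0$.

Let $z\in\partial D$. Since $\partial D$ is Lipschitz, there are points $x_\tau$ and $x_\tau'$ within distance $Cd$ of $z$ such that
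\begin{equation}\label{cork}
B(x_\tau,2d)\subset\Omega,\qquad B(x'_\tau,2d)\subset D .
\end{equation}
We move the antenna to $x_\tau$, as in the methods of singular sources and probes (see \cite{I3}). Put $f=f_{x_\tau,d}$, $w=R(\tau)f$ and $w_0=R_0(\tau)f$. Then
\begin{equation}\label{var}
J:=\langle f,w\rangle=\max_{v\in\cV}\big(2\langle f,v\rangle-\fa(v,v)\big),
\end{equation}
where the maximum is over real $v$. Let $J_0$ and $\fa_0$ be the corresponding quantities without an obstacle. By \eqref{mean},
$$J-J_0=\mu^2I(x_\tau,\tau),\qquad \mu=\mu(\tau d)\to1.$$
In the acoustic case $w_0=\mu\Phi(\cdot-x_\tau)$ outside $B(x_\tau,d)$.

If extension by zero embeds $\cV$ in the free form domain, then \eqref{var} becomes
\begin{equation}\label{proj}
J_0-J=\min_{v\in\cV}\fa_0(w_0-v,w_0-v).
\end{equation}
This applies when $\Sigma=\partial D$, and to perfect conductors.

\begin{lemma}\label{local}
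Let two acoustic obstacles coincide in a ball $B(z,r)$, together with their boundary conditions. Here $z$ is any point, and one obstacle may be empty. Let $|x_\tau-z|\le Cd$ and $B(x_\tau,2d)\subset\Omega_1$. Then $I_1(x_\tau,\tau)-I_2(x_\tau,\tau)$ is negligible.
\end{lemma}

\begin{proof}
We use an Agmon estimate. For every bounded Lipschitz function $\chi$,
\begin{equation}\label{ims}
\fa_1(\chi w_1,\chi w_1)=\langle f,\chi^2w_1\rangle+\int_{\Omega_1}|\nabla\chi|^2w_1^2\,dy .
\end{equation}
Take $\chi(y)=\exp(\frac\tau2\min(|y-z|,r))$. Then $|\nabla\chi|\le\tau\chi/2$, so
$$\tfrac34\tau^2\|\chi w_1\|_{L^2}\le\|\chi f\|_{L^2}=O(\tau^3).$$
Hence the $L^2$ norm of $w_1$ outside $B(z,r/2)$ is negligible.

Next take $\chi\in C_c^\infty(B(z,r))$ equal to $1$ on $B(z,r/2)$. Then $\chi w_1\in\cV_2$, and the forms $\fa_1$ and $\fa_2$ agree on it. By \eqref{var} and \eqref{ims},
$$J_2\ge J_1-\int_{\Omega_1}|\nabla\chi|^2w_1^2\,dy.$$
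The last integral is negligible. The reverse inequality follows by exchanging the two obstacles.
\end{proof}

\begin{lemma}\label{signs}
Let $z\in\partial D$, and choose $x_\tau$ as in \eqref{cork}. The following hold with some $c>0$ for all large $\tau$.

{\rm(i)} If $z$ lies in the relative interior of $\Sigma$, then $I(x_\tau,\tau)\le-c\tau^2$.

{\rm(ii)} If $z\notin\Sigma$, then $I(x_\tau,\tau)\ge c\tau^2$.

{\rm(iii)} Let $D_1=D_2=D$ in $B(z,r)$, and let $\Sigma_1\cup\Sigma_2$ be disjoint from this ball. Put $\lambda_j=\gamma_j\tau+\beta_j$. If $\lambda_1-\lambda_2\ge c_0>0$ on $\partial D\cap B(z,r)$ for all large $\tau$, then
$$I_2(x_\tau,\tau)-I_1(x_\tau,\tau)\ge c\tau^{-4}.$$
\end{lemma}

\begin{proof}
On $B(x'_\tau,d)$ we have $|\nabla w_0|\ge cd^{-2}$. Therefore
\begin{equation}\label{inner}
\int_D|\nabla w_0|^2\,dy\ge cd^{-1}=c\tau^2 .
\end{equation}

(i) By Lemma \ref{local} we may assume $\Sigma=\partial D$. Then every $v\in\cV$ vanishes in $D$, and the claim follows from \eqref{proj} and \eqref{inner}.

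(ii) By Lemma \ref{local} we may assume $\Sigma=\emptyset$. Taking $v=w_0$ in \eqref{var} gives
$$J-J_0\ge\int_D|\nabla w_0|^2\,dy-\int_{\partial D}(\gamma\tau+\beta)w_0^2\,dS .$$
Since $\partial D$ is Lipschitz, $\int_{\partial D}|y-x_\tau|^{-2}\,dS\le C\log(1/d)$. So the boundary term is $O(\tau\log\tau)$, and \eqref{inner} gives the claim.

(iii) By Lemma \ref{local} we may assume that $D_1=D_2=D$ everywhere, that $\Sigma_1=\Sigma_2=\emptyset$, and that $\lambda_1=\lambda_2$ outside $B(z,r)$. Taking $v=w_1$ in \eqref{var} for $\cO_2$ gives
\begin{equation}\label{imp}
J_2-J_1\ge\int_{\partial D}(\lambda_1-\lambda_2)w_1^2\,dS\ge c_0\|w_1\|^2_{L^2(\partial D\cap B(z,r))}.
\end{equation}

To bound the last norm from below, let $v=\chi\Phi(\cdot-x'_\tau)$, where $\chi\in C_c^\infty(B(z,r))$ equals $1$ near $z$. Green's formula gives
$$\mu\Phi(x_\tau-x'_\tau)=\langle f,v\rangle=\fa_1(w_1,v)=\int_\Omega w_1(\tau^2-\Delta)v\,dy+\int_{\partial D}w_1(\lambda_1v-\partial_\nu v)\,dS .$$
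The left side is at least $c\tau^2$. The volume integral is negligible, because $(\tau^2-\Delta)v$ is supported in $\operatorname{supp}\nabla\chi$ and $\|w_1\|_{L^2}=O(\tau)$. On $\partial D$ we have $|\lambda_1v-\partial_\nu v|\le C\tau^4$. Hence
$$\|w_1\|_{L^2(\partial D\cap B(z,r))}\ge c\tau^{-2},$$
and \eqref{imp} completes the proof.
\end{proof}

\begin{lemma}\label{pec}
Let $D$ be a perfect conductor. If $z\in\partial D$ and $x_\tau$ is as in \eqref{cork}, then $I(x_\tau,\tau)\le-c\tau^4$ for large $\tau$. If $z\in\Omega$ and $x_\tau\to z$, then $I(x_\tau,\tau)$ is negligible.
\end{lemma}

\begin{proof}
Outside $B(x_\tau,d)$ we have
$$w_0=\mu\,\big(\be-\tau^{-2}\nabla(\be\cdot\nabla)\big)\Phi(\cdot-x_\tau).$$
Note that $|\nabla(\be\cdot\nabla)|y|^{-1}|\ge|y|^{-3}$ and $\tau d\to0$. So in the first case $|w_0|\ge c\tau^{-2}d^{-3}=c\tau^4$ on $B(x'_\tau,d)$. By \eqref{proj},
$$J_0-J\ge\tau^2\int_D|w_0|^2\,dy\ge c\tau^4.$$

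In the second case take $v=\chi w_0$ in \eqref{proj}, where $\chi\in C_c^\infty(\Omega)$ equals $1$ near $z$. This shows that $J_0-J$, which is nonnegative, is negligible.
\end{proof}

\section{Proof of the theorems}

We use the notation \eqref{F}. Under the assumptions of Theorem \ref{main}, \ref{maxwell} or \ref{potential}, Proposition \ref{thin} shows that all derivatives of $F$ at $x_0$ have delay $T$. By Proposition \ref{propagation},
\begin{equation}\label{key}
\partial^\alpha F(x,\cdot)\ \text{ has delay }\ T-2d_U(x_0,x)\qquad\text{for all }x\in U\text{ and all }\alpha.
\end{equation}
This is the only consequence of the data that we use.

\subsection{Obstacles: proof of Theorems \ref{main} and \ref{maxwell} and Corollary \ref{bistatic}}

We begin with two observations. First, $\partial D_j$ is Lipschitz. So for $z\in\partial D_j$ and small $r$, any two points of $\Omega_j\cap B(z,r)$ are joined in $\Omega_j$ by a path of length at most $Cr$.

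Second, consider the following property of a ball $B$:
\begin{equation}\label{star}
\Omega_1\cap B\subset\Omega_2,\ \text{ and $F(x,\cdot)$ has a fixed delay $\varepsilon>0$ for all }x\in\Omega_1\cap B .
\end{equation}
Suppose that \eqref{star} holds. Let $z'\in\partial D_1\cap B$, and choose $x_\tau$ as in \eqref{cork} for $D_1$ and $z'$. For large $\tau$ the ball $B(x_\tau,2d)$ lies in $U$. By \eqref{bound} and Lemma \ref{PW}(iii),
\begin{equation}\label{small}
|I_1(x_\tau,\tau)-I_2(x_\tau,\tau)|\le Cd^{-3}\tau^3e^{-\varepsilon(\tau-\tau_0)},
\end{equation}
which is negligible.

\medskip
\noindent{\bf Step 1.} We show that every path in $\Omega_2$ which starts at $x_0$ and has length less than $T/2$ lies in $\Omega_1$.

Suppose not, and let $z$ be its first point outside $\Omega_1$. Then $z\in\partial D_1\cap\Omega_2$, and the part of the path before $z$ lies in $U$. Let $B$ be a small ball centered at $z$. By the first observation, there is $\varepsilon>0$ such that $d_U(x_0,x)\le(T-\varepsilon)/2$ for all $x\in\Omega_1\cap B$. By \eqref{key}, property \eqref{star} holds.

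Choose $z'\in\partial D_1\cap B$ which lies either in the relative interior of $\Sigma_1$ or outside $\Sigma_1$. Such points are dense in $\partial D_1$. At $z'$, Lemma \ref{signs} gives $|I_1(x_\tau,\tau)|\ge c\tau^2$. Near $z'$ the obstacle $\cO_2$ coincides with the empty one, so $I_2(x_\tau,\tau)$ is negligible by Lemma \ref{local}. This contradicts \eqref{small}.

The same argument applies with the obstacles exchanged. This proves (i).

\medskip
\noindent{\bf Step 2.} Let $z$ be as in (ii). By Step 1 the path to $z$ lies in $\Omega_2$, except possibly for $z$. If $z$ were in $\Omega_2$, then Step 1 would give $z\in\Omega_1$. Hence $z\in\partial D_2$.

Let $B$ be a small ball centered at $z$. By the first observation, there is $\varepsilon>0$ such that, for $j=1,2$, each point of $\Omega_j\cap B$ is joined to $x_0$ in $\Omega_j$ by a path of length at most $(T-\varepsilon)/2$. By Step 1 these paths lie in $U$. Hence $\Omega_1\cap B=\Omega_2\cap B$, and so $D_1\cap B=D_2\cap B$. Moreover \eqref{star} holds, by \eqref{key}.

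\medskip
\noindent{\bf Step 3.} Suppose that a point of $B$ lies in the relative interior of $\Sigma_1$ but not in $\Sigma_2$. Then Lemma \ref{signs}(i) and (ii) contradict \eqref{small}. Taking closures gives $\Sigma_1\cap B\subset\Sigma_2$, and the reverse inclusion follows by symmetry.

Now let $z\notin\Sigma_1$. Shrink $B$ so that it misses $\Sigma_1$ and the coefficients are continuous on $\partial D_1\cap B$. If $\gamma_1\ne\gamma_2$ at a point $z'$ of this set, then Lemma \ref{signs}(iii) applies at $z'$, possibly after exchanging the obstacles. This contradicts \eqref{small}. So $\gamma_1=\gamma_2$ on $\partial D_1\cap B$. The same lemma then gives $\beta_1=\beta_2$ there. Theorem \ref{main} is proved.

\medskip
Theorem \ref{maxwell} follows from Steps 1 and 2, with Lemma \ref{pec} in place of Lemmas \ref{local} and \ref{signs}.

For Corollary \ref{bistatic}, apply Proposition \ref{thin} to $K$ on $U\times U$. It shows that all derivatives of $K$ at $(p,p')$ have delay $T$. For each $\alpha$, the function $y\mapsto\partial_x^\alpha K(p,y,\tau)$ has slowness $1$ on $U$. By Proposition \ref{propagation}, all derivatives of $K$ at $(p,p)$ have delay $T-d_U(p,p')$. Hence so do all derivatives of $F$ at $p$. This gives \eqref{key} with $x_0=p$ and the reduced time, and Steps 1--3 apply. \qed

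\subsection{Potentials: proof of Theorem \ref{potential}}

We show that the echoes determine the scattering amplitude averaged over the azimuth, at every scattering angle. Near the forward direction, the high frequency limit of this average is the Fourier transform of the potential.

After rescaling space and time we may assume $|x_0|=1$, so that $r_0<1$. Let $B$ be the unit ball, and put $q=q_1-q_2$. The resolvent identity gives $R_j-R_0=-R_0(q_j-q_jR_jq_j)R_0$. Hence, for $|x|>1$,
\begin{equation}\label{S}
F(x,\tau)=-\langle S(\tau)\Phi(x-\cdot),\Phi(x-\cdot)\rangle,\qquad\|S(\tau)-q\|_{L^2(B)\to L^2(B)}\le C/|\tau|,
\end{equation}
where $S=q-q_1R_1q_1+q_2R_2q_2$.

Fix a unit vector $n$. For $\kappa\in\C$ and $\tau\in\Pi$ define
$$A(\kappa,\tau)=\frac1{2\pi}\int_{|\omega|=1,\ \omega\perp n}\big\langle S(\tau)e^{(\kappa n+\varrho\omega)\cdot y},\,e^{(\kappa n-\varrho\omega)\cdot y}\big\rangle\,d\omega,\qquad\varrho^2=\tau^2-\kappa^2,$$
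where $y\in B$ is the variable of the pairing. The integral is even in $\varrho$, so $A$ is entire in $\kappa$. Since $|\varrho|\le|\kappa|+|\tau|$,
\begin{equation}\label{Abound}
|A(\kappa,\tau)|\le Ce^{4|\kappa|+2|\tau|}.
\end{equation}
In Steps 1--3, $\tau\ge\tau_0$ is real, and the constants $C$ may depend on $T$ and on the potentials.

\medskip
\noindent{\bf Step 1. Integration over planes.} Let $p>1$, and let $x=pn+x'$ with $x'\perp n$. For $y\in B$, Weyl's plane wave expansion reads
$$\Phi(x-y)=\frac1{(2\pi)^2}\int_{\eta\perp n}e^{i\eta\cdot x'}\,\frac{e^{-\kappa p}}{2\kappa}\,e^{(\kappa n-i\eta)\cdot y}\,d\eta,\qquad\kappa=\sqrt{\tau^2+|\eta|^2}.$$
Insert this in \eqref{S}. Plancherel's theorem in $x'$ and polar coordinates in $\eta$ give
$$\int_{x\cdot n=p}F(x,\tau)\,dS=-\frac1{8\pi}\int_\tau^\infty e^{-2\kappa p}A(\kappa,\tau)\,\frac{d\kappa}\kappa .$$
Differentiate in $p$, and put $a(u)=A(\tau+u,\tau)$. We obtain
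\begin{equation}\label{h}
h(p):=4\pi e^{2p\tau}\int_{x\cdot n=p}\partial_nF(x,\tau)\,dS=\int_0^\infty e^{-2up}a(u)\,du .
\end{equation}

\medskip
\noindent{\bf Step 2. Smallness of $h$ on an interval.} Let $|x|\ge2$. By \eqref{S},
$$|\partial_nF(x,\tau)|\le C|\tau|e^{-(2|x|-2)\re\tau}$$
on all of $\Pi$. We also have $d_U(x_0,x)\le\pi+|x|-1$. So \eqref{key} and Lemma \ref{PW}(iii) give
$$|\partial_nF(x,\tau)|\le C\tau e^{-(T-2\pi+2-2|x|)\tau},$$
with $C$ independent of $x$. The geometric mean of the two bounds, with weights $3/4$ and $1/4$, is at most $C\tau e^{-(|x|+T/4-3)\tau}$. Integrating over the plane, we get
\begin{equation}\label{slit}
|h(p)|\le Ce^{(13-T/4)\tau}\qquad(4\le p\le5).
\end{equation}

\medskip
\noindent{\bf Step 3. Inversion of \eqref{h}.} By \eqref{Abound}, $|a(u)|\le Ce^{6\tau+4|u|}$. Cauchy's estimate then gives $|a^{(k)}(0)|\le Ce^{6\tau}(k+1)4^k$. For $p>2$ we may therefore integrate the Taylor series of $a$ term by term:
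$$h(p)=\sum_{k\ge0}\frac{a^{(k)}(0)}{(2p)^{k+1}}.$$
Thus $h$ extends holomorphically to $2<|p|\le\infty$, and $|h(p)|\le Ce^{6\tau}$ for $|p|\ge3$. Moreover
$$a(u)=\frac1{\pi i}\oint_{|p|=6}e^{2up}h(p)\,dp .$$

Consider the domain $\{3<|p|\le\infty\}\setminus[4,5]$. Let $\theta>0$ be the minimum, over the circle $|p|=6$, of the harmonic measure of the slit $[4,5]$ in this domain. This is an absolute constant. By \eqref{slit} and the two constants theorem,
$$|h(p)|\le Ce^{(13-\theta T/4)\tau}\qquad(|p|=6).$$
Hence $|a(u)|\le Ce^{(25-\theta T/4)\tau}$ for $|u|\le\tau$. We choose $C_0=104/\theta$. Then
\begin{equation}\label{real}
|A(c\tau,\tau)|\le Ce^{-\tau}\qquad(0\le c\le1,\ \tau\ge\tau_0).
\end{equation}

\medskip
\noindent{\bf Step 4. The high frequency limit.} For $0\le c\le1$ and $\tau\in\Pi$,
$$A(c\tau,\tau)=\frac1{2\pi}\int\big\langle S(\tau)e^{\tau\omega_+\cdot y},e^{\tau\omega_-\cdot y}\big\rangle\,d\omega,\qquad\omega_\pm=cn\pm\sqrt{1-c^2}\,\omega .$$
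The vectors $\omega_\pm$ are real unit vectors. So $e^{-2\tau}A(c\tau,\tau)$ is holomorphic and bounded on $\Pi$, uniformly in $c$. By \eqref{real} and Lemma \ref{PW}, it has delay $3$, and
$$|A(c\tau,\tau)|\le C_1e^{-\re\tau}\qquad(0\le c\le1,\ \tau\in\Pi)$$
with $C_1$ independent of $c$ and $\tau$.

Fix $\xi\ge0$ and $\sigma\ge\tau_0$. Put $\tau=\sigma+ik$ and $c=\xi/(2k)$, and let $k\to+\infty$. By \eqref{S},
$$A(c\tau,\tau)=\int q(y)e^{2c\tau n\cdot y}\,dy+O(e^{2\sigma}/k)\longrightarrow\int q(y)e^{i\xi n\cdot y}\,dy .$$
The limit does not depend on $\sigma$, and its modulus is at most $C_1e^{-\sigma}$. Letting $\sigma\to\infty$ shows that it is zero. Since $n$ and $\xi$ are arbitrary, $q=0$. \qed

\section{Summary and open problems}

A finite record of the echo is not analytic in the position of the antenna. Nevertheless, the time up to which two echoes agree can be propagated from one point, at a cost of twice the distance travelled. An ample aperture provides the starting point. Near a boundary, an arbitrarily short record reveals the obstacle and its boundary condition. Together these facts give uniqueness up to geodesic distance $T/2$. The same continuation principle, followed by a passage to nearly forward scattering, determines a potential.

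The following questions are not settled here.
\begin{itemize}
\item Analytic curves and surfaces are not ample. So our theorems do not cover the exact sphere of \cite{RU,LL}, or far field backscattering.
\item We prove no stability estimate. The passage from a curve to its neighbourhood uses exact data, and we expect it to be very unstable.
\item The constant $C_0$ is far from optimal. We do not know whether finite monostatic records determine a variable sound speed in three dimensions.
\end{itemize}

\section{Appendix}

\subsection{Proof of Proposition \ref{apertures}}

(i) Let $g$ be smooth near $x_0$, with Taylor coefficients $c_\alpha$. The numbers $\alpha_1+\sqrt2\,\alpha_2+\sqrt3\,\alpha_3$ are distinct, and only finitely many lie below any bound. If $g$ is not flat at $x_0$, let $b$ be the smallest such number with $c_\alpha\ne0$. Then
$$g\big(x_0+(r,r^{\sqrt2},r^{\sqrt3})\big)\sim c_\alpha r^b\qquad(r\to0).$$
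So $g$ cannot vanish on a sequence of these points tending to $x_0$. Thus (A) holds.

\medskip
(ii) Let $O$ be the interior of $\Gamma\cap S$ relative to $\Gamma$. It is nonempty and differs from $\Gamma$. Since $\Gamma$ is connected, $O$ has a boundary point $x_0\in\Gamma$. This point lies on $S$, and the two surfaces are tangent there.

Choose analytic coordinates centered at $x_0$ in which $S=\{y_3=0\}$. Near $x_0$ the surface $\Gamma$ is a graph $y_3=g(y')$. The function $g$ vanishes on an open set whose closure contains $0$, so it is flat at $0$. It does not vanish identically near $0$, because $x_0\notin O$. Thus (B) holds.

\medskip
(iii) Choose a countable dense set of interior points $u\in\mathcal M$. At each of them fix a coordinate line $\sigma\mapsto u(\sigma)$ with $u(0)=u$. Write $\psi^{(k)}$ for the $k$-th derivative of $\psi(u(\sigma))$ at $\sigma=0$.

For an integer $m\ge1$, let $Z(u,m)$ be the set of all $\psi$ for which there is a formal power series $g$ on $\R^n$ such that
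\begin{itemize}
\item $|\partial^\alpha g(0)|\le m^{|\alpha|+1}\alpha!^2$ for all $\alpha$, and $|\nabla g(0)|\ge1/m$;
\item the formal series $g(\psi(u(\sigma))-\psi(u))$ in $\sigma$ is zero.
\end{itemize}
The series which satisfy the first condition form a compact set under coefficientwise convergence. Hence $Z(u,m)$ is closed.

We claim that $Z(u,m)$ has no interior. By the chain rule, the two conditions imply
$$|\nabla g(0)\cdot\psi^{(k)}|\le C_k,$$
where $C_k$ depends only on $m$, $k$ and $\psi^{(1)},\dots,\psi^{(k-1)}$. Given $\psi$ and $k$, we can assign any values to $\psi^{(k)},\dots,\psi^{(k+n-1)}$ without changing the lower derivatives. To do so, add a polynomial in $\sigma$ which vanishes to order $k$, multiplied by a cut-off function with small support. This perturbation is arbitrarily small in $C^{k-1}$.

Choose these $n$ derivatives, one after another, to be sufficiently large multiples of the $n$ coordinate vectors. The displayed inequalities then force $|\nabla g(0)|<1/m$. So the perturbed map is not in $Z(u,m)$. Since $k$ is arbitrary, the claim follows.

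Now let $\psi$ lie outside all the sets $Z(u,m)$. Such $\psi$ form a residual set. Let $g\in G^2$ be defined near $\psi(u_0)$, and suppose that $g\circ\psi=0$ near $u_0$. Then $\nabla g(\psi(u))=0$ for all $u$ in our countable set near $u_0$, since otherwise $\psi\in Z(u,m)$ for large $m$. By continuity, $(\nabla g)\circ\psi=0$ near $u_0$. The derivatives of $g$ are again in $G^2$, so the argument can be repeated. Hence $g$ is flat at $\psi(u_0)$, and (A) holds with $s=2$. \qed

\begin{thebibliography}{99}

\bibitem{AQ} M.~L. Agranovsky and E.~T. Quinto, Injectivity sets for the Radon transform over circles and complete systems of radial functions, J. Funct. Anal. 139 (1996), 383--414.

\bibitem{B} J. Boman, A local vanishing theorem for distributions, C. R. Acad. Sci. Paris S\'er. I Math. 315 (1992), 1231--1234.

\bibitem{C} T.~J. Christiansen, Inverse obstacle problems with backscattering or generalized backscattering data in one or two directions, Asymptot. Anal. 81 (2013), 315--335.

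\bibitem{I1} M. Ikehata, The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval: III. Sound-soft obstacle and bistatic data, arXiv:1302.2389.

\bibitem{I2} M. Ikehata, Extracting the geometry of an obstacle and a zeroth-order coefficient of a boundary condition via the enclosure method using a single reflected wave over a finite time interval, arXiv:1310.8047.

\bibitem{I3} M. Ikehata, Extracting discontinuity using the probe and enclosure methods, arXiv:2006.12728.

\bibitem{Is} V. Isakov, On uniqueness of obstacles and boundary conditions from restricted dynamical and scattering data, Inverse Probl. Imaging 2 (2008), 151--165.

\bibitem{KR} R. Kress and W. Rundell, Inverse obstacle scattering using reduced data, SIAM J. Appl. Math. 59 (1998), 442--454.

\bibitem{La} M.~M. Lavrent'ev, On an inverse problem for the wave equation, Dokl. Akad. Nauk SSSR 157 (1964), 520--521.

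\bibitem{Le} G. Lebeau, Un probl\`eme d'unicit\'e forte pour l'\'equation des ondes, Comm. Partial Differential Equations 24 (1999), 777--783.

\bibitem{LL} J. Li and X. Liu, Inverse obstacle scattering from multi-frequency near-field backscattering data, arXiv:2604.09642.

\bibitem{LLS} J. Li, X. Liu and Q. Shi, Identifying convex obstacles from backscattering far field data, arXiv:2505.11850.

\bibitem{Liu} X. Liu, The interior inverse scattering problem from backscattering data: spectral comparison and uniqueness results, arXiv:2610.08011.

\bibitem{M} A. Majda, High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering, Comm. Pure Appl. Math. 29 (1976), 261--291.

\bibitem{RU} Rakesh and G. Uhlmann, The point source inverse back-scattering problem, arXiv:1403.1766.

\bibitem{SU} P. Stefanov and G. Uhlmann, Is a curved flight path in SAR better than a straight one?, SIAM J. Appl. Math. 73 (2013), 1596--1612.

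\end{thebibliography}

\end{document}
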